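\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Teich}{\mathcal{T}(S)}
\newcommand{\Mod}{\operatorname{Mod}_S}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\betti}{b^{(2)}_1}

\newtheorem{prop}{Proposition}[section]
\newtheorem{proposition}[prop]{Proposition}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{assumption}{Assumption}

\newtheorem*{thmsurf}{Theorem~\ref{thm:surfaces}}
\newtheorem*{thmrad}{Theorem~\ref{thm:radius}}
\newtheorem*{thmhyp}{Theorem~\ref{thm:hyperbolic}}

\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

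\begin{document}

\title[A Multiplicative Ergodic Theorem]
{A Multiplicative Ergodic Theorem for Mapping Classes
and for Automorphisms of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Oseledets' theorem for ergodic products of
automorphisms of any torsion-free hyperbolic group. Almost surely, every
conjugacy class has a Lyapunov exponent. The number of positive exponents is at
most the first $\ell^2$-Betti number, and quasiconvex subgroups take the place
of the Oseledets flag. For mapping class groups we prove a two-sided version,
which extends the Nielsen--Thurston decomposition to ergodic cocycles, and we
deduce a Berger--Wang formula. The starting point is the horofunction
compactification of Thurston's Lipschitz metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected oriented surface of finite type and negative Euler
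characteristic, with Teichm\"uller space $\Teich$ and extended mapping class
group $\Mod$. Fix $b\in\Teich$, and let $\ell$ be its length function on the
space $\ML$ of compactly supported measured laminations. For $\gamma\in\Mod$,
the distance from $b$ to $\gamma^{-1}b$ in Thurston's Lipschitz
metric~\cite{thurston_minimal} is
\begin{align}
\label{eqn:norm}
L(\gamma):=\log\sup_{\eta\neq0}\frac{\ell(\gamma\eta)}{\ell(\eta)}.
\end{align}
So $e^{L}$ is a kind of operator norm. There is a spectral theorem to go with
it: Thurston~\cite{thurston_diffeos} showed that, for each simple closed curve
$\alpha$, the sequence $\ell(\gamma^n\alpha)^{1/n}$ converges to one of finitely
many numbers. Those greater than $1$ are the stretch factors of the
pseudo-Anosov pieces of $\gamma$.

For matrices, the theorem of Oseledets~\cite{oseledets} carries spectral theory
over from powers of one matrix to arbitrary stationary products. The purpose of
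this paper is to do the same for mapping classes, and for automorphisms of
hyperbolic groups.

Throughout, $\theta$ is an invertible ergodic measure-preserving transformation
of a standard probability space $(\Omega,\Prob)$. A \emph{cocycle} is a
measurable map $\omega\mapsto\phi_\omega$ from $\Omega$ to the group in
question. For $n\ge0$, we write
\begin{align*}
\phi^n_\omega:=\phi_{\theta^{n-1}\omega}\cdots\phi_{\theta\omega}\phi_\omega
\qquad\text{and}\qquad
\phi^{-n}_\omega:=(\phi^n_{\theta^{-n}\omega})^{-1}.
\end{align*}
The cocycle is \emph{integrable} if $L(\phi_\omega)+L(\phi_\omega^{-1})$ is.
In this case $L(\phi^n_\omega)/n$ converges almost surely and in mean to a
constant $\lambda\ge0$, the \emph{top exponent}, by Kingman's theorem. The
forward and backward \emph{Lyapunov exponents} of $\eta$ are
\begin{align*}
\chi^\pm_\omega(\eta):=
   \lim_{n\to\infty}\frac1n\log\ell(\phi^{\pm n}_\omega\eta),
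\end{align*}
when these limits exist.

Walsh~\cite{walsh} identified the horofunction compactification of the
Lipschitz metric with the Thurston compactification.
Karlsson~\cite{karlsson} combined this with the method
of~\cite{karlsson_ledrappier} to obtain the first step of an Oseledets theorem:
there is a random measured lamination such that every curve crossing it has
exponent $\lambda$. Horbez~\cite{horbez} proved the corresponding statement for
automorphisms of free groups. When the factors are \emph{independent}, he
obtained all the exponents, for both free groups and surfaces. To our knowledge,
the existence of the remaining exponents for a general ergodic cocycle was not
known in either setting.

A measured lamination is \emph{arational} in a subsurface $W$ if it is contained
in $W$ and crosses every non-peripheral simple closed curve of $W$. The
geometric intersection number is denoted by $i(\cdot,\cdot)$.

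\begin{thmsurf}
Let $\phi$ be an integrable cocycle in $\Mod$. For almost every $\omega$, there
are disjoint connected essential subsurfaces $W_1,\dots,W_m$, with $m\ge0$,
numbers $\lambda_j>0$, and uniquely ergodic measured laminations $\mu_j^+$ and
$\mu_j^-$, arational in $W_j$ and crossing each other, such that every non-zero
$\eta\in\ML$ satisfies
\begin{align}
\label{eqn:spectrum}
\chi^\pm_\omega(\eta)=
\begin{cases}
\max\{\lambda_j\mid i(\eta,\mu_j^\pm)>0\}, & \text{if this set is non-empty},\\
\max\{-\lambda_j\mid a_j>0\}, & \text{if $\eta=\sum_j a_j\mu^\pm_j$},\\
0, & \text{otherwise}.
\end{cases}
\end{align}
These data are unique up to order and scale, and $\phi_\omega$ takes the data of
$\omega$ to those of $\theta\omega$.

If $W_1=S$, then $x_n:=(\phi^n_\omega)^{-1}b$ converges to $[\mu_1^\pm]$ in the
Thurston boundary as $n\to\pm\infty$, and there is a Teichm\"uller geodesic
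$\mathcal{G}$ with $d_T(x_n,\mathcal{G}(\lambda n))=o(|n|)$.
\end{thmsurf}

Here $d_T$ is the Teichm\"uller distance. When $\Omega$ is a point, the $W_j$
are the pseudo-Anosov pieces of a mapping class. The case $W_1=S$ occurs exactly
when every curve has positive exponent. The conclusions in this case extend to
all integrable stationary processes the convergence theorem of Kaimanovich and
Masur~\cite{kaimanovich_masur} and the tracking theorem of
Tiozzo~\cite{tiozzo}, which concern random walks. For a random walk, the forward
and backward limits are independent, and so are easily seen to differ. In
general there is no such reason, and the main point of the proof is to show that
these two laminations cross. We do this in Lemma~\ref{lem:transverse}, by an
argument modelled on the growth lemmas used for random piecewise expanding maps;
compare~\cite{buzzi}.

Let $\tau(\gamma):=\lim_k L(\gamma^k)/k$. This is the logarithm of the largest
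stretch factor of $\gamma$, or zero if $\gamma$ has no pseudo-Anosov piece.

\begin{thmrad}
For every integrable cocycle in $\Mod$, almost surely
$\limsup_{n\to\infty}\tau(\phi^n_\omega)/n=\lambda$.
\end{thmrad}

For matrices, this formula is due to Avila and Bochi~\cite{avila_bochi}. It
implies that the joint spectral radius of a finite set of mapping classes can be
computed from the stretch factors of their products
(Corollary~\ref{cor:berger_wang}). This is the analogue of the theorem of Berger
and Wang~\cite{berger_wang}; see~\cite{breuillard_fujiwara} for versions in
hyperbolic and symmetric spaces.

The forward part of the theory holds much more generally. Let $G$ be a
torsion-free hyperbolic group with word length $|\cdot|$, and let
$\ell(g):=\lim_k|g^k|/k$ be the stable length, which depends only on the
conjugacy class of $g$. Formula~(\ref{eqn:norm}), with the supremum taken over
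$g\neq1$, defines $L$ on $\Out(G)$. We denote by $\betti(G)$ the first
$\ell^2$-Betti number.

\begin{thmhyp}
Let $G$ be a torsion-free hyperbolic group, and let $\phi$ be an integrable
cocycle in $\Out(G)$. There is a set $\Lambda$ of at most $\betti(G)$ positive
numbers such that the following hold for almost every $\omega$.
\begin{enumerate}
\item For every $g\neq1$, the exponent $\chi^+_\omega(g)$ exists and belongs to
$\Lambda\cup\{0\}$.
\item Let $t\ge0$, and call a non-trivial subgroup \emph{$t$-slow} if all its
non-trivial elements have exponent at most $t$. Then each $t$-slow subgroup lies
in a unique maximal one. The maximal ones are quasiconvex and malnormal, and
form finitely many conjugacy classes.
\end{enumerate}
\end{thmhyp}

This applies in particular to $\Out(F_N)$. The bound on the number of exponents
is attained for some groups, and the theorem also gives exponents for elements
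under cocycles in $\Aut(G)$; see Section~\ref{sec:exponents}. Invertibility of
$\theta$ plays no role here, since one may pass to the natural extension.

For a single automorphism, the existence and finiteness of the growth rates are
known, in a finer form that includes polynomial factors. See
Levitt~\cite{levitt} for free groups, and Coulon, Hilion, Horbez and
Levitt~\cite{chhl} for toral relatively hyperbolic groups. Our proof uses
neither train tracks nor the JSJ decomposition. As in the work of Levitt and of
Horbez, we descend through the point stabilisers of $\R$-trees. Poincar\'e
recurrence forces these trees to have trivial arc stabilisers, and then
$\betti$ drops at each step.

We do not obtain a two-sided theorem, or an analogue of
Theorem~\ref{thm:radius}, for general hyperbolic groups. Nor do we treat groups
with torsion, or toral relatively hyperbolic groups. The latter would be a
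natural common setting for Theorem~\ref{thm:hyperbolic} and Oseledets' theorem
for integer matrices.

Section~\ref{sec:equivariant} contains the ergodic theory common to both
settings. Theorems~\ref{thm:surfaces} and~\ref{thm:radius} are proved in
Sections~\ref{sec:laminations} and~\ref{sec:radius}. In Section~\ref{sec:trees}
we attach a random $\R$-tree to a cocycle in $\Out(G)$, and in
Section~\ref{sec:stabilisers} we study its point stabilisers. The proof of
Theorem~\ref{thm:hyperbolic} is completed in Section~\ref{sec:exponents}.

\section{Equivariant horofunctions}
\label{sec:equivariant}

Let $\Gamma$ be a countable group acting on a set $\C$. Let
$\ell\colon\C\to(0,\infty)$ be a function such that
$L(\gamma):=\log\sup_a\ell(\gamma a)/\ell(a)$ is finite and non-negative for all
$\gamma\in\Gamma$. The definitions of the introduction make sense in this
generality. We fix an integrable cocycle $\phi$ in $\Gamma$, with top exponent
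$\lambda$.

\begin{assumption}
\label{ass:compact}
There is a set $\K$ of pairwise non-proportional functions $\C\to[0,\infty)$,
compact and metrisable for pointwise convergence, which contains a multiple
$f_0$ of $\ell$ and has the following properties.
\begin{enumerate}
\item For some $\kappa\ge1$, every $f\in\K$ satisfies
$\kappa^{-1}\le\sup f/\ell\le\kappa$.
\item For $f\in\K$ and $\gamma\in\Gamma$, we have
$f\circ\gamma=e^{\sigma(f,\gamma)}\,(f\cdot\gamma)$ with $f\cdot\gamma\in\K$,
and the real number $\sigma(f,\gamma)$ depends continuously on $f$.
\end{enumerate}
\end{assumption}

It follows that
\begin{align}
\label{eqn:sigma}
-L(\gamma^{-1})-2\log\kappa\le\sigma(f,\gamma)\le L(\gamma)+2\log\kappa,
\qquad
\sigma(f_0,\gamma)\ge L(\gamma)-2\log\kappa.
\end{align}

An \emph{extension} of $\Omega$ is an invertible ergodic system on a standard
probability space that has $\Omega$ as a factor. We use the same notation for an
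extension and for the cocycle pulled back to it. A property of the sequence
$(\phi^n_\omega)_{n\in\Z}$ that holds almost surely on an extension also holds
almost surely on $\Omega$. For a function $c$ on $\Omega$, we denote by $c_n$
its Birkhoff sums, defined for $n\in\Z$ by $c_0=0$ and
$c_{n+1}=c_n+c\circ\theta^n$.

The next proposition is essentially due to Karlsson and
Ledrappier~\cite{karlsson_ledrappier}. We include the proof because we need the
equivariance~(\ref{eqn:equivariant}).

\begin{proposition}
\label{prop:equivariant}
Suppose that Assumption~\ref{ass:compact} holds. After passing to an extension,
there are a measurable map $\omega\mapsto f_\omega\in\K$ and an integrable
function $c$ of mean $\lambda$ such that
\begin{align}
\label{eqn:equivariant}
f_{\theta\omega}\circ\phi_\omega=e^{c(\omega)}f_\omega.
\end{align}
Almost surely, $\chi^+_\omega(a)=\lambda$ for every $a\in\C$ with
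$f_\omega(a)>0$.
\end{proposition}

\begin{proof}
On $\Omega\times\K$, define
\begin{align*}
\Theta(\omega,f):=(\theta\omega,f\cdot\phi_\omega^{-1})
\qquad\text{and}\qquad
c(\omega,f):=-\sigma(f,\phi_\omega^{-1}).
\end{align*}
The map $\Theta$ is invertible, and the second coordinate
satisfies~(\ref{eqn:equivariant}). By~(\ref{eqn:sigma}), we have
$c_n(\omega,f)\le L(\phi^n_\omega)+2\log\kappa$ for all $f$, while
\begin{align*}
c_n(\omega,f_0\cdot\phi^n_\omega)=\sigma(f_0,\phi^n_\omega)
   \ge L(\phi^n_\omega)-2\log\kappa.
\end{align*}
Let $p_n$ be the law of $(\omega,f_0\cdot\phi^n_\omega)$, and let
$q_n:=\frac1n\sum_{k<n}\Theta^k_*p_n$. Then $q_n$ has marginal $\Prob$, and
$\int c\,dq_n$ tends to $\lambda$.

The probability measures on $\Omega\times\K$ with marginal $\Prob$ form a
compact set when tested against functions that are measurable in $\omega$,
continuous in $f$, and dominated by an integrable function of $\omega$;
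see~\cite[\S1.5]{arnold}. The function $c$ is of this kind, and this class of
functions is preserved by $\Theta$. So any limit point of $q_n$ is invariant and
gives $c$ the mean $\lambda$. Almost every ergodic component of this limit has
marginal $\Prob$ and gives $c$ a mean of at most $\lambda$, hence exactly
$\lambda$. Such a component is the required extension.

The last statement follows from Birkhoff's theorem and the inequalities
\begin{align*}
\kappa^{-1}e^{c_n(\omega)}f_\omega(a)
 =\kappa^{-1}f_{\theta^n\omega}(\phi^n_\omega a)
 \le\ell(\phi^n_\omega a)\le e^{L(\phi^n_\omega)}\ell(a).
\end{align*}
\end{proof}

When $\lambda>0$, the function $f_\omega$ can have no intrinsic length scale.

\begin{lemma}
\label{lem:noscale}
Assume $\lambda>0$. Let $v$ be a Borel function from the cone over $\K$ to
$[0,\infty]$ such that $v(f\circ\gamma)=v(f)$ and $v(tf)=t\,v(f)$, for all
$\gamma\in\Gamma$ and $t>0$. Then, almost surely, $v(f_\omega)$ is $0$ or
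$\infty$.
\end{lemma}

\begin{proof}
We have $v(f_{\theta^n\omega})=e^{c_n(\omega)}v(f_\omega)$, and $c_n(\omega)$
tends to infinity. By Poincar\'e recurrence, the set where
$k^{-1}\le v(f_\omega)\le k$ is null for each $k$.
\end{proof}

The following lemma lets us replace a random subsurface, or a random subgroup,
by a fixed one.

\begin{lemma}
\label{lem:inducing}
Let $\Gamma$ act on a countable set, and let $\mathcal{Y}_\omega$ be a
measurable family of finite subsets with
$\phi_\omega\mathcal{Y}_\omega=\mathcal{Y}_{\theta\omega}$. Fix $Y$ such that
$A:=\{\omega\mid Y\in\mathcal{Y}_\omega\}$ has positive measure. For
$\omega\in A$, let $r(\omega)$ be the least $n\ge1$ with $\phi^n_\omega Y=Y$.

Then $\omega\mapsto\theta^{r(\omega)}\omega$ is an invertible measure-preserving
map of $A$ with finitely many ergodic components. On each of them, $r$ has a
finite mean $\bar r$, and $\psi_\omega:=\phi^{r(\omega)}_\omega$ is an
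integrable cocycle in the stabiliser of $Y$. Almost surely, if $a\in\C$ has
forward or backward exponent $\chi$ for $\psi$, then its corresponding exponent
for $\phi$ is $\chi/\bar r$.
\end{lemma}

\begin{proof}
The cardinality of $\mathcal{Y}_\omega$ is almost surely constant. Give the set
of pairs $(\omega,Y')$ with $Y'\in\mathcal{Y}_\omega$ the product of $\Prob$ and
counting measure. This finite measure is preserved by the invertible map
$(\omega,Y')\mapsto(\theta\omega,\phi_\omega Y')$. A non-null invariant set has
measure at least $1$, so there are finitely many ergodic components. The map in
the statement is the first return map to $A\times\{Y\}$.

By Kac's formula, both $r$ and
\begin{align*}
E(\omega):=\sum_{k<r(\omega)}
   \big(L(\phi_{\theta^k\omega})+L(\phi_{\theta^k\omega}^{-1})\big)
\end{align*}
are integrable on $A$. So $\psi$ is integrable. By Birkhoff's theorem, as
$k\to\pm\infty$, the $k$th return occurs at time $k\bar r+o(|k|)$, and the value
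of $E$ there is $o(|k|)$. This value bounds the variation of
$\log\ell(\phi^n_\omega a)$ until the next return, for every $a$.
\end{proof}

\section{Stable and unstable laminations}
\label{sec:laminations}

In this section and the next, $\Gamma=\Mod$ and $\C=\ML\setminus\{0\}$.

For $z$ in the Thurston compactification, let $i(z,\cdot)$ be the length
function $\ell_z$ if $z\in\Teich$, and the intersection number with a
representative of $z$ otherwise. Let $\mathcal{L}_z$ be the multiple of
$i(z,\cdot)$ with $\sup\mathcal{L}_z/\ell=1$. Walsh~\cite[\S3]{walsh} showed
that $z\mapsto\mathcal{L}_z$ is an embedding for uniform convergence on compact
sets, and that the functions $\Psi_z(x):=\log\sup\mathcal{L}_z/\ell_x$ make up
the horofunction compactification of the Lipschitz metric. So
Assumption~\ref{ass:compact} holds for the set $\K$ of all $\mathcal{L}_z$, with
$\kappa=1$ and $\sigma(\mathcal{L}_z,\gamma)=\Psi_z(\gamma b)$.

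We also use the theorem of Choi and Rafi~\cite{choi_rafi} that the Lipschitz and
Teichm\"uller distances differ by a bounded amount on the thick part. Thus
\begin{align}
\label{eqn:choi_rafi}
L(\gamma)=d_T(b,\gamma b)+O(1)=L(\gamma^{-1})+O(1).
\end{align}

\begin{lemma}
\label{lem:pair}
Assume $\lambda>0$. After passing to an extension, there are measurable families
$\mu_\omega$ and $\nu_\omega$ of measured laminations without closed leaves, and
integrable functions $c$ and $c'$ of mean $\lambda$, such that
$i(\mu_\omega,\cdot)$ and $i(\nu_\omega,\cdot)$ belong to $\K$ and
\begin{align}
\label{eqn:pair}
\phi_\omega\mu_\omega=e^{-c(\omega)}\mu_{\theta\omega},
\qquad
\phi_\omega\nu_\omega=e^{c'(\omega)}\nu_{\theta\omega}.
\end{align}
\end{lemma}

\begin{proof}
Take $f_\omega$ from Proposition~\ref{prop:equivariant}. Applying
Lemma~\ref{lem:noscale} to the infimum of $f$ over simple closed curves, we see
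that $f_\omega$ does not come from a point of $\Teich$. So
$f_\omega=i(\mu_\omega,\cdot)$ with $\mu_\omega\in\ML$,
and~(\ref{eqn:equivariant}) becomes the first equation. Applying the same lemma
to the total weight of the closed leaves shows that there are none.

By~(\ref{eqn:choi_rafi}), the cocycle
$\omega\mapsto(\phi_{\theta^{-1}\omega})^{-1}$ over $\theta^{-1}$ also has top
exponent $\lambda$. The same argument for this cocycle gives $\nu_\omega$, on a
further extension.
\end{proof}

The laminations $\mu_\omega$ and $\nu_\omega$ lie in a fixed compact subset of
$\ML\setminus\{0\}$. Hence
\begin{align}
\label{eqn:contracted}
\chi^+_\omega(\mu_\omega)=\chi^-_\omega(\nu_\omega)=-\lambda.
\end{align}
The intersection number is $\Mod$-invariant and satisfies
$i(\eta,\xi)\le C\ell(\eta)\ell(\xi)$. So, for each choice of sign,
\begin{align}
\label{eqn:crossing}
\chi^\pm_\omega(\xi)=-\lambda\ \text{ and }\ i(\eta,\xi)>0
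\qquad\text{imply}\qquad \chi^\pm_\omega(\eta)=\lambda.
\end{align}

Recall that an arational lamination is minimal, and that any non-zero measured
lamination having zero intersection number with it has the same support. By
ergodicity, $\mu_\omega$ is arational in $S$ with probability $0$ or $1$.

\begin{lemma}
\label{lem:transverse}
If $\mu_\omega$ is almost surely arational in $S$, then
$i(\mu_\omega,\nu_\omega)>0$ almost surely.
\end{lemma}

\begin{proof}
Otherwise, by ergodicity, $\mu_\omega$ and $\nu_\omega$ almost surely have the
same support. Let $\mathcal{F}_\omega$ be its lift to the universal cover
$\mathbb{H}^2$ of $b$. An \emph{interval} of $\mathcal{F}_\omega$ is a set
consisting of two leaves, possibly equal, together with all leaves separating
them. It is \emph{short} if the two extreme leaves are joined by a geodesic arc
of length at most $1$. It is then the set of leaves meeting this arc. The
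$\mu_\omega$-measure of short intervals is bounded, uniformly in $\omega$.

Fix $N$ with $N\lambda>\log2$. A lift of $\phi^N_\omega$ acts on the circle at
infinity, and takes each interval $I$ of $\mathcal{F}_\omega$ to an interval
$I'$ of $\mathcal{F}_{\theta^N\omega}$, which we call its image.
By~(\ref{eqn:pair}),
\begin{align}
\label{eqn:interval}
\mu_{\theta^N\omega}(I')=e^{c_N(\omega)}\mu_\omega(I),
\qquad
\nu_{\theta^N\omega}(I')=e^{-c'_N(\omega)}\nu_\omega(I).
\end{align}
We make two claims about a short interval $I$.

The first is that $I'$ is a union of at most $e^{u(\omega)}$ short intervals,
where $u\ge0$ is integrable. Indeed, the endpoints of two disjoint geodesics at
distance $d$ make $\mathbb{H}^2$ into a quadrilateral, whose modulus $M(d)$ is
increasing in $d$ and at least $d/\pi$. The class $\phi^N_\omega$ has a
representative of dilatation $K:=\exp(2d_T(b,\phi^N_\omega b))$. So the extreme
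leaves of $I'$ are at distance at most $\pi KM(1)$. We cut an arc joining them
into pieces of length at most $1$, and use~(\ref{eqn:choi_rafi}).

The second is that there is $\delta(\omega)>0$ such that $I'$ is a union of at
most two short intervals whenever $\nu_\omega(I)<\delta(\omega)$. More
precisely, if $k$ is an arc of length at most $1$ joining the extreme leaves of
$I$, then the leaves meeting either half of $k$ have short image. Suppose that
this fails for a sequence of arcs $k_j$ whose $\nu_\omega$-measures tend to
zero. After applying deck transformations and passing to a subsequence, we may
assume that $k_j$ converges to a possibly degenerate arc $k$. No leaf crosses
the interior of $k$ transversely, because every leaf is in the support of
$\nu_\omega$. So each half of $k$ meets exactly one leaf, the one through its
outer endpoint. The leaves meeting the corresponding half of $k_j$ converge
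uniformly to this leaf. Their images therefore converge uniformly to a single
leaf, and form a short interval for large $j$. This contradiction proves the
claim. We take $\delta(\omega)$ to be the infimum of the $\nu_\omega$-measures
of the arcs for which the assertion fails. This is an infimum over the fibres of
a Borel set, and so is measurable for the completed $\sigma$-algebra.

Choose $\delta_0>0$ so small that the set
$B:=\{\omega\mid\delta(\omega)\le\delta_0\}$ satisfies
\begin{align}
\label{eqn:badset}
N\int_B u\,d\Prob<N\lambda-\log2.
\end{align}
Take a typical $\omega$, and write $\omega_j:=\theta^{jN}\omega$. Let $I_0$ be a
short interval of $\mathcal{F}_\omega$ of positive $\mu_\omega$-measure. Given
$I_j$, write its image as a union of the least possible number of short
intervals, and let $I_{j+1}$ be one of these having the greatest
$\mu_{\omega_{j+1}}$-measure.

By~(\ref{eqn:interval}), $\nu_{\omega_j}(I_j)$ tends to zero. So, for large $j$,
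the second claim applies to $I_j$ unless $\omega_j\in B$, and we get
\begin{align*}
\log\mu_{\omega_{j+1}}(I_{j+1})-\log\mu_{\omega_j}(I_j)
   \ge c_N(\omega_j)-\log2-(u1_B)(\omega_j).
\end{align*}
The averages of $c_N(\omega_j)$ tend to $N\lambda$. Since $u\ge0$, the upper
limit of the averages of $(u1_B)(\omega_j)$ is at most $N\int_Bu\,d\Prob$.
By~(\ref{eqn:badset}), $\mu_{\omega_j}(I_j)$ tends to infinity. This is
impossible, as the $I_j$ are short.
\end{proof}

\begin{lemma}
\label{lem:irreducible}
If $\mu_\omega$ is almost surely arational in $S$, then almost surely both
$\mu_\omega$ and $\nu_\omega$ are arational and uniquely ergodic. Moreover,
$x_n:=(\phi^n_\omega)^{-1}b$ converges to $[\mu_\omega]$ as $n\to+\infty$ and to
$[\nu_\omega]$ as $n\to-\infty$, and there is a Teichm\"uller geodesic
$\mathcal{G}_\omega$ with $d_T(x_n,\mathcal{G}_\omega(\lambda n))=o(|n|)$.
\end{lemma}

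\begin{proof}
Suppose that $\nu_\omega$ is not arational. The boundary curves of the
subsurfaces filled by its minimal components then form a non-empty finite
equivariant set. These curves have exponent zero by Lemma~\ref{lem:inducing}.
But they cross $\mu_\omega$, which contradicts~(\ref{eqn:crossing}).

By Lemma~\ref{lem:transverse}, every non-zero measured lamination crosses
$\mu_\omega$ or $\nu_\omega$. Such a pair is realised by the vertical and
horizontal foliations of a unique quadratic differential, which depends
continuously on the pair~\cite{gardiner_masur}. Let $\mathcal{G}_\omega$ be the
corresponding Teichm\"uller geodesic, parameterised so that $\mu_\omega$ has
extremal length $e^{-2t}$ at $\mathcal{G}_\omega(t)$. By~(\ref{eqn:pair}), we
have
$\phi_\omega\mathcal{G}_\omega(t)=\mathcal{G}_{\theta\omega}(t-c(\omega))$.
Setting $D(\omega):=d_T(b,\mathcal{G}_\omega(0))$, we obtain
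\begin{align*}
d_T\big(x_n,\mathcal{G}_\omega(c_n(\omega))\big)=D(\theta^n\omega),
\qquad\text{for all $n\in\Z$}.
\end{align*}

By Poincar\'e recurrence, $D(\theta^n\omega)$ is bounded along a subsequence in
each time direction. So both ends of $\mathcal{G}_\omega$ return to a compact
subset of moduli space at arbitrarily large times. By Masur's
criterion~\cite{masur}, this implies that $\mu_\omega$ and $\nu_\omega$ are
uniquely ergodic.

For the tracking, we argue as in~\cite{tiozzo}. The function
$|D\circ\theta-D|$ is at most $d_T(b,\phi_\omega b)+|c(\omega)|$, and so is
integrable. By Birkhoff's theorem $D(\theta^n\omega)/n$ converges as
$n\to\pm\infty$, and by recurrence the limits are zero. It remains to note that
$c_n=\lambda n+o(|n|)$.

Finally, $\mathcal{L}_{x_n}(\mu_\omega)\le\ell(\phi^n_\omega\mu_\omega)$ tends
to zero as $n\to+\infty$. So every limit point $z$ of $x_n$ satisfies
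$\mathcal{L}_z(\mu_\omega)=0$, and hence equals $[\mu_\omega]$. The other
direction is treated in the same way.
\end{proof}

\begin{theorem}
\label{thm:surfaces}
Let $\phi$ be an integrable cocycle in $\Mod$. For almost every $\omega$, there
are disjoint connected essential subsurfaces $W_1,\dots,W_m$, with $m\ge0$,
numbers $\lambda_j>0$, and uniquely ergodic measured laminations $\mu_j^+$ and
$\mu_j^-$, arational in $W_j$ and crossing each other, such
that~\textup{(\ref{eqn:spectrum})} holds for every non-zero $\eta\in\ML$. These
data are unique up to order and scale, and $\phi_\omega$ takes the data of
$\omega$ to those of $\theta\omega$.

If $W_1=S$, then $x_n:=(\phi^n_\omega)^{-1}b$ converges to $[\mu_1^\pm]$ in the
Thurston boundary as $n\to\pm\infty$, and there is a Teichm\"uller geodesic
$\mathcal{G}$ with $d_T(x_n,\mathcal{G}(\lambda n))=o(|n|)$.
\end{theorem}

\begin{proof}
By~(\ref{eqn:spectrum}), the $\mu_j^\pm$ are, up to scale, the minimal
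laminations on which $\chi^\pm_\omega$ is negative. This gives uniqueness.
Equivariance follows, since
$\chi^\pm_{\theta\omega}\circ\phi_\omega=\chi^\pm_\omega$.

We prove existence by induction on $\dim\ML$. There is nothing to prove if this
dimension is zero. If $\lambda=0$, then all exponents vanish
by~(\ref{eqn:choi_rafi}), and we take $m=0$. So assume $\lambda>0$, and apply
Lemma~\ref{lem:pair}.

If $\mu_\omega$ is arational in $S$, we take $m=1$, $W_1=S$,
$\lambda_1=\lambda$, $\mu_1^+=\mu_\omega$ and $\mu_1^-=\nu_\omega$. All the
assertions follow from~(\ref{eqn:contracted}), (\ref{eqn:crossing}), and
Lemmas~\ref{lem:transverse} and~\ref{lem:irreducible}.

Otherwise, let $\beta_\omega$ be the non-empty multicurve formed by the
boundaries of the subsurfaces filled by the minimal components of $\mu_\omega$.
It is equivariant, so its curves have exponent zero in both directions, by
Lemma~\ref{lem:inducing}. Apply the same lemma to the set of components of
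$S\setminus\beta_\omega$. For each possible component $Y$, we get a cocycle in
the mapping class group of $Y$, regarded as a punctured surface. By compactness,
the length function of a complete hyperbolic metric on $Y$ is comparable to
$\ell$ on $\ML(Y)$. So this cocycle is integrable, and its exponents may be
computed using $\ell$. By induction, and since there are only countably many
$Y$, almost surely each component of $S\setminus\beta_\omega$ carries data
satisfying~(\ref{eqn:spectrum}) for the laminations that it contains. We take
the union of these data. All the $W_j$ are proper subsurfaces, and
$\lambda_j=\chi_\omega^+(\mu_j^-)\le\lambda$.

Let $W$ be the subsurface filled by a minimal component $\mu'$ of $\mu_\omega$.
By~(\ref{eqn:contracted}), $\chi^+_\omega(\mu')\le-\lambda$. As $\mu'$ is
arational in $W$, it follows that $W$ is one of the $W_j$, with
$\lambda_j=\lambda$.

Now let $\eta\neq0$. If $\eta$ crosses $\beta_\omega$, then it crosses the
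boundary of such a $W$, and therefore both of the laminations attached to $W$.
So $\chi^\pm_\omega(\eta)=\lambda$ by~(\ref{eqn:crossing}), in agreement
with~(\ref{eqn:spectrum}). If $\eta$ does not cross $\beta_\omega$, it is a sum
of weighted curves of $\beta_\omega$ and of laminations in the complementary
components. Length is additive, so the exponent of $\eta$ is the largest of the
exponents of the summands. This again gives~(\ref{eqn:spectrum}).
\end{proof}

\section{The spectral radius}
\label{sec:radius}

\begin{theorem}
\label{thm:radius}
For every integrable cocycle in $\Mod$, almost surely
$\limsup_{n\to\infty}\tau(\phi^n_\omega)/n=\lambda$.
\end{theorem}

\begin{proof}
Since $0\le\tau\le L$, we need only prove the lower bound, assuming $\lambda>0$.
We follow the induction in the previous proof.

Suppose first that $\mu_\omega$ is arational in $S$. By
Lemma~\ref{lem:transverse}, there is $\epsilon>0$ such that the open cone
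$U:=\{\eta\mid i(\mu_\omega,\eta)>\epsilon\,\ell(\eta)\}$ contains $\nu_\omega$.
For $\eta\in U$, equations~(\ref{eqn:pair}) give
\begin{align}
\label{eqn:expand}
\ell(\phi^n_\omega\eta)&\ge i(\mu_{\theta^n\omega},\phi^n_\omega\eta)
   \ge\epsilon\,e^{c_n(\omega)}\ell(\eta),\\
\notag
i(\nu_{\theta^n\omega},\phi^n_\omega\eta)&\le e^{-c'_n(\omega)}\ell(\eta).
\end{align}
By recurrence, there is a sequence of times $n\to+\infty$ along which
$\nu_{\theta^n\omega}$ converges to $\nu_\omega$. Along this sequence, for any
choice of $\eta_n\in U$, every limit point of
$\phi^n_\omega\eta_n/\ell(\phi^n_\omega\eta_n)$ has zero intersection number
with $\nu_\omega$. By Lemma~\ref{lem:irreducible}, it is a multiple of
$\nu_\omega$. Hence $\phi^n_\omega U\subset U$ for all large $n$ in the
sequence. For such $n$ we may iterate~(\ref{eqn:expand}), and we get
$\tau(\phi^n_\omega)\ge c_n(\omega)+\log\epsilon$, as required.

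In the other case, let $W$ be the subsurface filled by a minimal component of
$\mu_\omega$. The cocycle $\psi$ induced on $W$ has top exponent at least
$\bar r\lambda$, since some lamination in $W$ has this exponent. The value of
$\tau$ on a mapping class preserving $W$ is at least its value on the
restriction to $W$, because the two length functions on $\ML(W)$ are comparable.
As $\psi^k_\omega$ is the restriction of $\phi^n_\omega$ with $n=k\bar r+o(k)$,
the result follows from the inductive hypothesis.
\end{proof}

\begin{corollary}
\label{cor:berger_wang}
For every non-empty finite set $F\subset\Mod$,
\begin{align*}
\lim_{n\to\infty}\frac1n\max_{\gamma\in F^n}L(\gamma)
   =\sup_{n\ge1}\frac1n\max_{\gamma\in F^n}\tau(\gamma).
\end{align*}
\end{corollary}

\begin{proof}
Taking powers shows that the left side is at least the right. By the variational
principle for continuous subadditive sequences~\cite{schreiber}, the left side
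is the top exponent of the cocycle $\omega\mapsto\omega_0$ for some ergodic
shift-invariant measure on $F^\Z$. Now apply Theorem~\ref{thm:radius}.
\end{proof}

\section{Limit trees}
\label{sec:trees}

In this section and the next, $G$ is a non-cyclic torsion-free hyperbolic group
with finite symmetric generating set $\Sigma$. We take $\Gamma=\Out(G)$, acting
on the set $\C$ of non-trivial conjugacy classes, and extend functions on $\C$
by zero to the identity. The stable length $\ell$ is bounded below on $\C$ by a
positive constant, and this implies that $L\ge0$. Each non-trivial element of
$G$ lies in a unique maximal cyclic subgroup, and this subgroup is malnormal.

A \emph{small tree} is an $\R$-tree with a minimal isometric action of $G$ that
has no global fixed point and whose arc stabilisers are trivial or cyclic.
Stabilisers of arcs are always pointwise. We refer to~\cite{culler_morgan} for
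the basic theory. A small tree is irreducible and is determined by its
translation length function $f$. Each of its arcs lies in the axis of some
element. The characteristic set of $g$ is its axis if $f(g)>0$, and its fixed
set otherwise; in the latter case $g$ is \emph{elliptic}. The distance between
the characteristic sets of $g$ and $h$ is
\begin{align*}
d_f(g,h):=\tfrac12\max\{0,\,f(gh)-f(g)-f(h)\}.
\end{align*}

For $\gamma\in\Out(G)$, represented by an automorphism of the same name, let
\begin{align*}
\Delta(\gamma):=\min_{x\in G}\max_{s\in\Sigma}|x^{-1}\gamma(s)x|.
\end{align*}
Then $\ell\circ\gamma\le\Delta(\gamma)\,\ell$.

\begin{theorem}[Bestvina~\cite{bestvina}, Paulin~\cite{paulin}]
\label{thm:paulin}
If $\gamma_n$ are distinct elements of $\Out(G)$, then a subsequence of
$(\ell\circ\gamma_n)/\Delta(\gamma_n)$ converges pointwise to the length
function of a small tree.
\end{theorem}

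Let $\mathcal{N}(f)$ be the maximum of $f$ on $\Sigma\cup\Sigma^2$. Define $\K$
to be the closure, for pointwise convergence, of the set of functions
$(\ell\circ\gamma)/\mathcal{N}(\ell\circ\gamma)$. This plays the role of the
Thurston compactification.

\begin{lemma}
\label{lem:K}
The set $\K$ satisfies Assumption~\ref{ass:compact}. Each of its elements is a
multiple of some $\ell\circ\gamma$ or is the length function of a small tree.
\end{lemma}

\begin{proof}
By Serre's lemma, $\mathcal{N}$ is positive on the length function of any action
of $G$ on an $\R$-tree without global fixed point. So Theorem~\ref{thm:paulin}
gives the second statement, and also a constant $\kappa$ such that
$\Delta(\gamma)\le\kappa\,\mathcal{N}(\ell\circ\gamma)$ for all $\gamma$. Hence
\begin{align*}
f\circ\gamma\le\kappa\,\mathcal{N}(f\circ\gamma)\,\ell,
\qquad\text{for all $f\in\K$ and $\gamma\in\Out(G)$},
\end{align*}
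since this inequality passes to limits. Taking $\gamma=1$, we see that $\K$ is
compact and that $\sup f/\ell\le\kappa$. The equation $\mathcal{N}(f)=1$ gives
$\sup f/\ell\ge1/\mathcal{N}(\ell)$. The inequality also shows that
$\mathcal{N}(f\circ\gamma)>0$, and so
$\sigma(f,\gamma)=\log\mathcal{N}(f\circ\gamma)$ is continuous in $f$.
\end{proof}

\begin{lemma}
\label{lem:bounded_arcs}
In a small tree $T$, the arcs with non-trivial stabiliser have bounded length.
\end{lemma}

\begin{proof}
Choose $x\in T$, and let $K$ be the union of the arcs $[x,sx]$ for $s\in\Sigma$.
By minimality, every arc of $T$ is covered by finitely many translates of $K$.

Suppose that $g\neq1$ fixes an arc $I$ whose length is more than twice the total
length of $K$. Cut $I$ into finitely many subarcs, and translate each of them
into $K$. Some non-degenerate arc of $K$ is covered three times. So $I$ contains
non-degenerate arcs $J$, $h_1J$ and $h_2J$ with disjoint interiors. Both $g$ and
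$h_jgh_j^{-1}$ fix $h_jJ$, and hence they lie in a common cyclic group. By
malnormality, $h_1$ and $h_2$ belong to the maximal cyclic subgroup containing
$g$. Since $g$ is elliptic, this subgroup fixes a point $o$. The midpoints of
the three arcs are then equidistant from $o$. But an arc in a tree contains at
most two points at a given distance from $o$.
\end{proof}

\begin{proposition}
\label{prop:trivial_arcs}
Let $\phi$ be an integrable cocycle in $\Out(G)$ with $\lambda>0$, and let
$f_\omega$ be given by Proposition~\ref{prop:equivariant}. Almost surely,
$f_\omega$ is the length function of a small tree with trivial arc stabilisers.
\end{proposition}

\begin{proof}
The function $f\mapsto\inf_\C f$ is positive and finite on the positive
multiples of $\ell\circ\gamma$. By Lemmas~\ref{lem:noscale} and~\ref{lem:K},
$f_\omega$ is therefore the length function of a small tree.

Now define
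\begin{align*}
v(f):=\sup\big\{d_f(h,h')-d_f(h,g)-d_f(g,h')\ \big|\
      g,h,h'\in G,\ g\neq1,\ f(g)=0\big\},
\end{align*}
with $v(f):=0$ if there is no such $g$. This function is non-negative, Borel,
invariant and homogeneous. We claim that, for a small tree, it is the supremum
of the lengths of the arcs with non-trivial stabiliser.

Indeed, the expression in the supremum is at most the diameter of the fixed set
of $g$. Conversely, suppose that $g$ fixes an arc $[x,y]$, contained in the axis
of an element $k$. By irreducibility, some axis shares no end with that of $k$.
Translating it by large positive and negative powers of $k$, we obtain elements
$h$ and $h'$ such that the bridge between their axes contains $[x,y]$. For
these, the expression is at least the length of $[x,y]$.

By Lemma~\ref{lem:bounded_arcs}, $v(f_\omega)$ is finite. So it is zero, by
Lemma~\ref{lem:noscale}.
\end{proof}

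\section{Point stabilisers}
\label{sec:stabilisers}

In a tree with trivial arc stabilisers, a non-trivial elliptic element has a
unique fixed point. Together with Serre's lemma, this shows that any subgroup
consisting of elliptic elements fixes a point. So the non-trivial point
stabilisers are the maximal non-trivial subgroups on which the length function
vanishes. They are malnormal, and distinct ones intersect trivially.

A \emph{free splitting} of a group is an action without global fixed point on a
simplicial tree with trivial edge stabilisers. We need the following special
case of Guirardel's form of the structure theorem of Rips and Sela.

\begin{theorem}[{\cite[Theorem~5.1]{guirardel}}]
\label{thm:guirardel}
Let a finitely generated torsion-free group $H$ act minimally on an $\R$-tree
$T$, with no global fixed point and with trivial arc stabilisers. Let $F$ be a
finite set of elliptic elements, and suppose that $H$ has no free splitting in
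which all elements of $F$ are elliptic. Then $T$ is a graph of actions, each
vertex action of which is simplicial, or is an action on a line with dense
orbits, or is dual to an arational measured foliation on a compact surface.
\end{theorem}

The conclusion means that $T$ is covered by an invariant family of
non-degenerate closed subtrees, the \emph{pieces}, on which their stabilisers
act in one of the three ways listed. Two pieces share at most one point, and
each arc is covered by finitely many pieces. The \emph{skeleton} is the
bipartite simplicial tree whose vertices are the pieces and the points lying in
more than one piece, with edges given by inclusion. The group $H$ acts minimally
on it, and so with finite quotient; see~\cite[\S1]{guirardel}. In a piece of
surface type, the non-trivial point stabilisers are the boundary subgroups of
the surface.

We also need some standard properties of $\betti$; see~\cite{lueck}. It is
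finite and non-negative for finitely generated groups, and vanishes for $\Z$.
For the fundamental group of a compact surface of negative Euler characteristic,
it is minus this characteristic. For a finite graph of groups with infinite
cyclic edge groups, it is the sum of its values on the vertex groups. Finally,
if $G_1,\dots,G_k$ are infinite, $F_r$ is free of rank $r$, and $k+r\ge1$, then
\begin{align}
\label{eqn:free_product}
\betti(G_1*\dots*G_k*F_r)=\sum_j\betti(G_j)+k+r-1.
\end{align}

For free groups, the next result follows from the work of Gaboriau and
Levitt~\cite{gaboriau_levitt}. Its first assertion is a known consequence of
Rips theory.

\begin{proposition}
\label{prop:stabilisers}
Let $T$ be a small tree with trivial arc stabilisers. Its non-trivial point
stabilisers are quasiconvex and form finitely many conjugacy classes. If
$H_1,\dots,H_p$ represent these classes, then
\begin{align*}
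\sum_{j=1}^p\betti(H_j)\le\betti(G)-1.
\end{align*}
\end{proposition}

\begin{proof}
For a finite set $F$ of non-trivial elliptic elements, take a Grushko
decomposition $G=G_1*\dots*G_k*F_r$ relative to $F$. Thus each element of $F$
has a conjugate in some $G_j$, and $G_j$ has no free splitting in which the
conjugates that it contains are elliptic. When $F$ is enlarged, each new factor
is a free product of conjugates of old factors and a free group. So the pair
$(r,k)$ decreases lexicographically, unless the factors are unchanged up to
conjugacy. Choose $F$ so as to minimise $(r,k)$. Then every elliptic element is
conjugate into some $G_j$. By the remark at the start of the section, applied to
the Bass--Serre tree, so is every non-trivial point stabiliser of $T$.

Each $G_j$ is a free factor, and hence is quasiconvex and hyperbolic. If $G_j$
fixes a point of $T$, then the only non-trivial point stabiliser contained in it
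is $G_j$ itself.

Suppose that $G_j$ fixes no point, and let $T_j$ be its minimal subtree. The
fixed point of a non-trivial elliptic element of $G_j$ lies in $T_j$. So the
non-trivial point stabilisers of $T$ contained in $G_j$ are point stabilisers
for the action on $T_j$. We apply Theorem~\ref{thm:guirardel} to this action.

No piece is a line with dense orbits, since its stabiliser would act faithfully
on it and so would contain $\Z^2$. Elements that are elliptic in $T_j$ are
elliptic in the skeleton. So no edge of the skeleton has trivial stabiliser, for
otherwise collapsing the other orbits of edges would give a free splitting of
the excluded kind. Likewise no piece is simplicial, since we could blow up the
corresponding vertex of the skeleton to this piece and collapse the original
edges.

Thus all pieces are of surface type, and the skeleton expresses $G_j$ as a
finite graph of groups with infinite cyclic edge groups. The vertex groups of
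such a splitting are quasiconvex~\cite[Proposition~1.2]{bowditch}. A non-trivial
point stabiliser is either the group of a vertex corresponding to a point, or a
cyclic boundary subgroup of one of the surfaces. So these stabilisers are
quasiconvex and form finitely many conjugacy classes. There is at least one
surface, and its Euler characteristic is negative, because its fundamental group
is a non-cyclic subgroup of $G$. Hence the sum of $\betti$ over these conjugacy
classes is at most $\betti(G_j)-1$.

If some $G_j$ fixes no point, the inequality now follows
from~(\ref{eqn:free_product}). If every $G_j$ fixes a point, then $k+r\ge2$,
because $G$ is not cyclic and has no global fixed point. The inequality again
follows from~(\ref{eqn:free_product}).
\end{proof}

\section{Lyapunov exponents}
\label{sec:exponents}

\begin{theorem}
\label{thm:hyperbolic}
Let $G$ be a torsion-free hyperbolic group, and let $\phi$ be an integrable
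cocycle in $\Out(G)$. There is a set $\Lambda$ of at most $\betti(G)$ positive
numbers such that the following hold for almost every $\omega$.
\begin{enumerate}
\item For every $g\neq1$, the exponent $\chi^+_\omega(g)$ exists and belongs to
$\Lambda\cup\{0\}$.
\item For each $t\ge0$, each $t$-slow subgroup lies in a unique maximal one. The
maximal ones are quasiconvex and malnormal, and form finitely many conjugacy
classes.
\end{enumerate}
\end{theorem}

\begin{proof}
The set of values of $\chi^+_\omega$ is $\theta$-invariant. So, by ergodicity,
it is enough for~(i) to show that almost surely all the exponents exist, are
non-negative, and take at most $\betti(G)$ positive values. We prove this
and~(ii) by induction on the integer part of $\betti(G)$.

If $\lambda=0$, then every exponent is zero, since $\ell$ is bounded below, and
there is nothing more to prove. This covers the case where $G$ is cyclic.

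Assume $\lambda>0$. Pass to an extension as in
Proposition~\ref{prop:equivariant}, and let $T_\omega$ be the tree given by
Proposition~\ref{prop:trivial_arcs}. Every element that is not elliptic in
$T_\omega$ has exponent $\lambda$. Let $\mathcal{Y}_\omega$ be the set of
conjugacy classes of non-trivial point stabilisers of $T_\omega$. By
Proposition~\ref{prop:stabilisers}, it is a finite subset of the countable set
of conjugacy classes of quasiconvex subgroups, and
\begin{align}
\label{eqn:drop}
1+\sum_{[H]\in\mathcal{Y}_\omega}\betti(H)\le\betti(G).
\end{align}
In particular, the case $\lambda>0$ does not occur when $\betti(G)<1$. Since
$\mathcal{Y}_\omega$ is determined by the zero set of $f_\omega$, it is
measurable, and it is equivariant by~(\ref{eqn:equivariant}).

Let $[H]$ belong to $\mathcal{Y}_\omega$ with positive probability, and apply
Lemma~\ref{lem:inducing}. The subgroup $H$ is its own normaliser, so the
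stabiliser of $[H]$ in $\Out(G)$ maps to $\Out(H)$. It is also quasiconvex, so
it is a torsion-free hyperbolic group whose own stable length is comparable to
the restriction of $\ell$. On each ergodic component, we therefore obtain an
integrable cocycle in $\Out(H)$. By~(\ref{eqn:drop}), the inductive hypothesis
applies to it. Dividing its exponents by $\bar r$ gives the exponents of the
elements of $H$ for $\phi$.

There are only countably many possibilities for $H$. So, almost surely, for
every non-trivial point stabiliser $H$ of $T_\omega$, the function
$\chi^+_\omega$ is defined and non-negative on $H\setminus\{1\}$, takes at most
$\betti(H)$ positive values there, and satisfies~(ii) within $H$. Together
with~(\ref{eqn:drop}), this proves~(i).

If $t\ge\lambda$, then $G$ itself is $t$-slow. If $t<\lambda$, then a $t$-slow
subgroup consists of elliptic elements, and so lies in exactly one point
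stabiliser. The maximal $t$-slow subgroups of $G$ are therefore those of the
point stabilisers. Statement~(ii) follows, because quasiconvexity and
malnormality are both transitive.
\end{proof}

The bound on $\Lambda$ cannot be improved in general. Take the fundamental group
of a closed hyperbolic $3$-manifold, for which $\betti=0$, and attach $p$
one-holed tori along generators of $p$ pairwise non-conjugate maximal cyclic
subgroups. The resulting group is hyperbolic by the combination
theorem~\cite{bestvina_feighn}, and has $\betti=p$. Pseudo-Anosov maps of the
tori with distinct stretch factors combine to give an automorphism with $p$
positive exponents.

\begin{corollary}
Let $G$ be a torsion-free hyperbolic group with finite generating set $\Sigma$,
and let $\phi$ be a cocycle in $\Aut(G)$ such that
$\log\max_{s\in\Sigma}(|\phi_\omega(s)|+|\phi_\omega^{-1}(s)|)$ is integrable.
Almost surely, $\frac1n\log|\phi^n_\omega(g)|$ converges for every $g\neq1$, and
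the positive limits lie in a fixed set of at most $\betti(G)+1$ numbers.
\end{corollary}

\begin{proof}
Extend each $\phi_\omega$ to $G*\langle z\rangle$ by fixing $z$. This gives an
integrable cocycle in $\Out(G*\Z)$. For the generating set
$\Sigma\cup\{z^{\pm1}\}$, the stable length of $gz$ is $|g|+1$. The result
follows from Theorem~\ref{thm:hyperbolic} and~(\ref{eqn:free_product}).
\end{proof}

\end{document}
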